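\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Dmu}{\boldsymbol{\mu}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
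\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\slope}{sl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}

\title{A Pairing Theorem for Tori in Instanton Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To a 3-manifold with torus boundary and a slope on that boundary we associate a coherent sheaf on a singular plane cubic. When two such manifolds are glued, we prove that for all but finitely many slopes the mod 2 framed instanton homology of the union is the cohomology of the tensor product of their sheaves. We deduce a closed formula for the mod 2 homology of the splice of two non-trivial knots, and show that its integral homology always has 2-torsion. This answers a question of Bhat for these homology spheres. We also determine the integral framed instanton homology of every Seifert fibred homology sphere as the cohomology of an explicit vector bundle.
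\end{abstract}

\maketitle

\section{Introduction}

Framed instanton homology assigns an abelian group $I^\#(Y,w;\Z)$ to a closed oriented 3-manifold $Y$ and a 1-cycle $w$ in it \cite{KM,Sca}. Over $\C$ it closely resembles Heegaard Floer homology, but over $\F=\Z/2$ it does not. Using a new exact triangle, Bhat \cite{Bha} found 2-torsion for the Poincar\'e sphere, and he asked whether every homology sphere other than $S^3$ has some. Li and Ye \cite{LY1} confirmed this for $\pm1$-surgery on non-trivial knots in $S^3$. Dimension formulae over $\F$ for surgeries on such knots were then found by Li and Ye \cite{LY2} and by Ghosh and Miller Eismeier \cite{GME}.

These results concern Dehn fillings. For gluing along an arbitrary torus, Heegaard Floer theory has the pairing theorem of Lipshitz, Ozsv\'ath and Thurston \cite{LOT} and its geometric form due to Hanselman, Rasmussen and Watson \cite{HRW}. We prove a pairing theorem for $I^\#$. The invariant of each piece is a sheaf on the cubic curve
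\[
E=\operatorname{Proj}A,\qquad A=\Z[t,x,y]\big/\big(y^2-x(x+\varepsilon t^2)^2\big),\qquad \deg(t,x,y)=(1,2,3).
\]
Here $\varepsilon=\pm1$ is a universal sign. We do not need its value, since the two curves are isomorphic over $\Z[i]$. The curve has a node in every characteristic other than 2, and a cusp in characteristic 2. The sheaf $\cO(1)$ is the degree one line bundle of the point $t=0$.

Throughout, $R$ is $\Z$, $\Z/N$ or a field. For an oriented framed knot $K\subset Y$ and a 1-cycle $w$ in its exterior, put
\[
\Gamma(K,w;R)=\bigoplus_{n\in\Z}\Gamma_n,\qquad \Gamma_n=I^\#(Y_n(K),w;R).
\]
We omit $w$ and $R$ when they are understood.

\begin{theorem}\label{thm:main}
The group $\Gamma(K,w;R)$ is a graded $A$-module, and its associated sheaf $\cF=\cF(K,w;R)$ on $E_R$ is coherent. It has the following properties.
\begin{enumerate}[label=(\roman*)]
\item The natural map $I^\#(Y_n(K),w;R)\to H^0(\cF(n))$ is surjective for all $n$ and bijective for large $n$. If $R\neq\Z$, its kernel has the same length as $H^1(\cF(n))$.
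\item The $0$-framed unknot in $S^3$ has $\cF=\cO$. The sheaf depends only on the homology class of $w$ in the exterior, and adding a meridian to $w$ does not change it locally. Floer's triangle for a knot in the exterior of $K$ induces an exact triangle of sheaves.
\item Let $R$ be $\Z$ or a field. If $K$ is rationally null-homologous and $\cF(K,w)$ is locally free, then for every $(K',w')$,
\[
\cF(K\#K',w+w')\cong\cF(K,w)\otimes\cF(K',w').
\]
\item For $R=\F$, the sheaf $\cF$ is a direct sum of a torsion sheaf and semistable vector bundles.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rmk:integral}
The $A$-action and the isomorphism in (iii) are induced by chain maps defined over $\Z$. In large degrees they preserve the $\Z/2$ grading of $I^\#$, so $\cF$ is the sum of an even and an odd part.
\end{remark}

Suppose now that $Y=M_1\cup M_2$, where each $M_i$ is a compact connected oriented 3-manifold with torus boundary. Any 1-cycle in $Y$ is homologous to some $w=w_1+w_2$ with $w_i\subset M_i$. Choose a slope $c$ on the torus and a slope dual to it. Taking these as meridian and longitude makes $M_i$ the exterior of a framed knot $K_i$, and $Y$ is $0$-surgery on $K_1\#K_2$. We call $\cF_i=\cF(K_i,w_i;\F)$ the sheaf of $M_i$ \emph{relative to} $c$. Write $\Delta$ for the distance between slopes.

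\begin{theorem}[Pairing theorem]\label{thm:pairing}
For all but finitely many slopes $c$,
\[
I^\#(M_1\cup M_2,w;\F)\cong H^0(E_\F,\cF_1\otimes\cF_2)\oplus H^1(E_\F,\cF_1\otimes\cF_2).
\]
Numerically, let $m_i$ be the finitely supported function from slopes to $\Z_{\geq0}$ such that $\dim I^\#(M_i(\beta),w_i;\F)=\sum_\alpha m_i(\alpha)\Delta(\alpha,\beta)$ for all but finitely many $\beta$. Then
\[
\dim I^\#(M_1\cup M_2,w;\F)=\sum_{\alpha,\beta}m_1(\alpha)\,m_2(\beta)\,\Delta(\alpha,\beta)+2\sum_\alpha h(\alpha)
\]
for integers $0\leq h(\alpha)\leq m_1(\alpha)m_2(\alpha)$.
\end{theorem}

The existence and uniqueness of $m_i$ are shown in the course of the proof. When $m_1$ and $m_2$ have disjoint supports, the Dehn fillings of the two pieces thus determine the homology of the union.

Our main application is to the \emph{splice} of two knots $J_1,J_2\subset S^3$, which is the union of their exteriors with meridians and longitudes exchanged. For a knot $J$ and a field $k$, there are integers $r_k(J)\geq|\nu_k(J)|$ such that, for $q>0$,
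\begin{equation}\label{eq:LY}
\dim I^\#(S^3_{p/q}(J);k)=q\,r_k(J)+|p-q\,\nu_k(J)|,
\end{equation}
unless $p/q=\nu_k(J)$ and this integer is even. This is due to Baldwin and Sivek \cite{BS1} over $\C$ and to Li and Ye \cite[Theorem 1.1]{LY2} in general; see also \cite{GME}.

\begin{theorem}\label{thm:splice}
Let $Y$ be the splice of two non-trivial knots $J_1,J_2\subset S^3$, and put $r_i=r_\F(J_i)$ and $\nu_i=\nu_\F(J_i)$. Then
\[
\dim I^\#(Y;\F)=r_1r_2+r_1|\nu_2|+r_2|\nu_1|+|\nu_1\nu_2-1|,
\]
and $I^\#(Y;\Z)$ contains 2-torsion.
\end{theorem}

Zentner \cite{Zen} proved that these manifolds have irreducible $SU(2)$ representations, and Baldwin and Sivek \cite{BS2} that they are not instanton L-spaces. The Heegaard Floer analogue of the latter result is due to Hedden and Levine \cite{HL}. Splices with twist knots were computed over $\C$ in \cite{LY3}. With the values $r_\F=|\nu_\F|=4$ for the trefoil given in \cite{GME}, our formula gives $63$ for two trefoils of the same handedness and $65$ otherwise.

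For Seifert fibred spaces we can work over $\Z$. Define vector bundles $\cV_r$ on $E$, for $r\in\Q$, as follows. For integers, $\cV_n=\cO(n)$. If $r<r'$ are Farey neighbours with mediant $r''$, we shall see that $\Ext^1(\cV_{r'},\cV_r)\cong\Z$, and $\cV_{r''}$ is the extension given by a generator.

\begin{theorem}\label{thm:seifert}
Let $Y$ be the Seifert fibred space over $S^2$ with unnormalised invariants $r_1,\dots,r_k\in\Q$, and let $w$ be the union of the singular fibres of even order. Then, as abelian groups,
\[
I^\#(Y,w;\Z)\cong H^0(E,\cW)\oplus H^1(E,\cW),\qquad \cW=\cV_{r_1}\otimes\dots\otimes\cV_{r_k}.
\]
\end{theorem}

If $|H_1(Y)|$ is odd then $w$ can be dropped, so this covers all Seifert fibred homology spheres. Their groups over $\C$ were computed by Alfieri, Baldwin, Dai and Sivek \cite{ABDS}. Integral computations for spherical manifolds and for $\Sigma(2,3,6k\pm1)$, by Daemi, Miller Eismeier and Scaduto, are announced in \cite{GME}.

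We do not settle Bhat's question in general. Also, away from characteristic 2 our gluing result requires the sheaf of one piece to be locally free, as it is for a Seifert fibred space over the disk relative to its fibre. This suggests the following.

\begin{question}
Is $\cF(K;\Z)$ the homology of a periodic complex of vector bundles on $E$ for which Theorem \ref{thm:main}(iii) holds without hypotheses?
\end{question}

\subsection{Motivation}

The heuristics in this subsection are not used in the proofs. Bhat \cite{Bha} motivates his triangle by Lagrangian intersections in the pillowcase. We pass to the mirror of that picture. For the punctured torus, Lekili and Perutz \cite{LP} recover a Weierstrass cubic from the Floer groups between lines of integer slope, and lines of rational slope become stable bundles. Here the instanton groups of the lens spaces $L(n,1)$ play that role. The resulting curve is a singular fibre of the Seiberg--Witten family $y^2=x(x^2+ux+1)$, which also underlies the blow-up formula of Fintushel and Stern \cite{FS}. We expect Bhat's triangle to correspond to the divisor $x+\varepsilon t^2=0$ through the singular point.

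In characteristic 2 there is an extra symmetry, which comes from the 2-torsion in $H^2(SO(3);\Z)$. It acts as a vector field on $E_\F$ that does not vanish at the cusp, and so our sheaves behave as if the curve were smooth. Kotelskiy, Watson and Zibrowius \cite{KWZ} found a comparable linearity in Khovanov homology. The treatment of torus gluing as surgery on a connected sum appears in Zemke's work \cite{Zem}.

\subsection{Organisation}

Section \ref{sec:app} deduces Theorems \ref{thm:pairing}--\ref{thm:seifert} from Theorem \ref{thm:main}. Section \ref{sec:inst} lists the gauge theory that we quote. Section \ref{sec:prelim} constructs the module structure and a product for connected sums. Section \ref{sec:moduli} contains the calculation special to characteristic 2, and Section \ref{sec:proof} proves Theorem \ref{thm:main}. A topological induction is deferred to Appendix \ref{app}.

\section{Proofs of Theorems \ref{thm:pairing}, \ref{thm:splice} and \ref{thm:seifert}}\label{sec:app}

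Besides \eqref{eq:LY}, we use the following known results.

\begin{proposition}\label{prop:facts}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item \cite{Sca} For a rational homology sphere, $\chi(I^\#(Y,w))=|H_1(Y)|$. For a lens space, $I^\#(Y,w;\Z)$ is free of this rank, by induction with Floer's triangle.
\item \cite{Sca} The group $I^\#(S^1\times S^2,w;\F)$ vanishes exactly when $w$ is non-zero mod 2.
\item \cite[Corollary 1.6]{Sca} $\dim I^\#(\Sigma(2,3,7);\C)=3$.
\item \cite[Theorem 1.1]{LY1} If $J\subset S^3$ is non-trivial, then $I^\#(S^3_{\pm1}(J);\Z)$ has 2-torsion. \qed
\end{enumerate}
\end{proposition}

For a coherent sheaf on a Weierstrass cubic over a field, write $\deg=\chi$, $\slope=\deg/\rk$ and $h^*=h^0+h^1$. Let $\cV$ be a semistable vector bundle, and let $\cG$ be torsion, or torsion-free and semistable. The dualising sheaf is trivial, so $H^0(\cG\otimes\cV)=\Hom(\cV^\vee,\cG)$ and $H^1(\cG\otimes\cV)=\Hom(\cG,\cV^\vee)^*$. Therefore
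\begin{equation}\label{eq:RR}
h^*(\cG\otimes\cV)=|\deg(\cG\otimes\cV)|\qquad\text{if this degree is non-zero.}
\end{equation}

\subsection{Seifert fibred spaces}\label{sec:seifert}

This subsection uses only parts (i)--(iii) of Theorem \ref{thm:main} and the fact that $E$ is a Weierstrass cubic over $\Z$.

For $r=p/q$ in lowest terms with $q>0$, let $O_r$ be the framed knot whose exterior is a solid torus in which the slope $-r$ bounds a disk. It is rationally null-homologous, its $n$-surgery is a lens space of order $|p+nq|$, and $0$-surgery on $O_r\#K$ is $Y_r(K)$. Let $w_r$ be the core of the solid torus if $q$ is even, and zero otherwise.

\begin{lemma}\label{lem:solid}
For every $w$, the sheaf $\cF(O_r,w;\Z)$ is locally free of rank $q$ and degree $p$, and it is semistable over every field. Moreover $\cF(O_r,w_r;\Z)\cong\cV_r$.
\end{lemma}

\begin{proof}
For large $n$, the group $\Gamma_n$ is free of rank $p+nq$. This gives the rank and degree, and shows that the sheaf commutes with change of coefficients.

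If $q=1$, then $O_r$ is a reframed unknot, and local freeness follows from Theorem \ref{thm:main}(ii). If $r''$ is the mediant of Farey neighbours $r<r'$, the three exteriors form a surgery triad. Since the ranks add, the triangle exhibits $\cF(O_{r''},w)$ as an extension of sheaves belonging to $O_r$ and $O_{r'}$. Local freeness follows by induction on the denominator.

Now work over a field and let $s>r$. The $0$-surgery on $O_r\#O_{-s}$ is a lens space. By parts (i) and (iii), the bundle $\cF(O_r,w)\otimes\cF(O_{-s})$ has $h^*=-\deg$, so it has no sections. A subsheaf $\cS\subset\cF(O_r,w)$ with $\slope\cS>s$ would produce a section by Riemann--Roch. As $s>r$ is arbitrary, $\cF(O_r,w)$ is semistable.

Exactly one of $r,r',r''$ has even denominator, so $w_r,w_{r'},w_{r''}$ occur together in one triangle. Assume inductively that the first two sheaves are $\cV_r$ and $\cV_{r'}$. Over every field $\cV_{r'}^\vee\otimes\cV_r$ has $h^0=0$ and $h^1=1$, so $\Ext^1(\cV_{r'},\cV_r)\cong\Z$. Semistability of the middle term forces $\cV_r$ to be the subsheaf, and the extension class to be non-zero modulo every prime.
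\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:seifert}]
The manifold $Y$ is $0$-surgery on $O_{r_1}\#\cdots\#O_{r_k}$. By part (iii), this knot has sheaf $\cW$. Its groups $\Gamma_n=H^0(\cW(n))$ are free for large $n$, so its sheaf over any $R$ is $\cW\otimes R$. By part (i), the groups $I^\#(Y,w;\Z/N)$ and $H^*(E,\cW/N\cW)$ have the same order for all $N$.

If a finitely generated free complex has total homology $\Z^b\oplus G$ with $G$ finite, then its homology mod $N$ has order $N^b|G/NG|^2$. These numbers determine $b$ and $G$, which proves the theorem.
\end{proof}

\subsection{The pairing theorem}

\begin{proof}[Proof of Theorem \ref{thm:pairing}]
Let $\cF$ be the sheaf of $(M,w)$ relative to any slope $c$, and write slopes as fractions with $c=1/0$. By part (iv), $\cF=\bigoplus_\alpha\cF^\alpha$, where $\cF^c$ is torsion and $\cF^{p/q}$ is zero or a semistable bundle with $\slope=-p/q$. Let $m(\alpha)$ be the greatest common divisor of the rank and degree of $\cF^\alpha$, so that $\rk\cF^\alpha=m(\alpha)\Delta(\alpha,c)$.

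Apply part (iii) with $O_\beta$ as the locally free factor. By part (i), Lemma \ref{lem:solid} and \eqref{eq:RR},
\[
\dim I^\#(M(\beta),w;\F)=h^*(\cF(O_\beta)\otimes\cF)=\sum_\alpha m(\alpha)\Delta(\alpha,\beta)
\]
whenever $\beta\neq c$ and $m(\beta)=0$. The right side extends to a piecewise linear function on $H_1(\partial M;\mathbb{R})$ whose corners determine $m$. Hence $m$ is unique and does not depend on $c$. In particular, the sheaf relative to $c$ is locally free whenever $m(c)=0$.

Choose $c$ outside the supports of $m_1$ and $m_2$, and different from the rational longitude of $M_1$. Parts (i) and (iii) give the asserted isomorphism. The gluing reverses orientation, so in the coordinates of $K_1$ the bundle $\cF_1^\alpha\otimes\cF_2^\beta$ has $\slope=\beta-\alpha$. Thus its degree is $\pm m_1(\alpha)m_2(\beta)\Delta(\alpha,\beta)$, and
\begin{equation}\label{eq:slope}
\slope(\cF_1^\alpha\otimes\cF_2^\beta)=\pm\frac{\Delta(\alpha,\beta)}{\Delta(\alpha,c)\Delta(\beta,c)},
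\end{equation}
where the sign is the cyclic order of $(\alpha,\beta,c)$.

The terms with $\alpha\neq\beta$ are now given by \eqref{eq:RR}. The term with $\alpha=\beta$ contributes $2h(\alpha)$, where $h(\alpha)=\dim\Hom((\cF_1^\alpha)^\vee,\cF_2^\alpha)$. Over $\overline\F$ the bundle $\cF_i^\alpha$ has at most $m_i(\alpha)$ stable factors, so $h(\alpha)\leq m_1(\alpha)m_2(\alpha)$.
\end{proof}

\subsection{Splices}

Let $J\subset S^3$ be a non-trivial knot, and put $r=r_\F(J)$ and $\nu=\nu_\F(J)$. Proposition \ref{prop:facts}(d) gives $r>0$. By \eqref{eq:LY}, the exterior has $m(\infty)=r$ and $m(\nu)=1$ in its standard coordinates. So, relative to any slope, its sheaf is $\cG\oplus\cL$, where $\cG$ belongs to the slope $\infty$ and $\cL$ to the slope $\nu$.

\begin{lemma}\label{lem:lines}
The integer $\nu$ is even. If $\cG$ is a vector bundle and $\cQ$ is a line bundle on $E_\F$ with $\deg(\cG\otimes\cQ)=0$, then $H^0(\cG\otimes\cQ)=0$.
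\end{lemma}

\begin{proof}
The curve $E_\F$ has two smooth $\F$-points, and hence two line bundles of each degree $d$. They are the sheaves of $O_d$ with $w$ zero and with $w$ the core, since these are distinct by Proposition \ref{prop:facts}(b).

Relative to the meridian of $J$, the summand $\cL$ is a line bundle of degree $-\nu$. Tensoring with the two line bundles of degree $\nu$ shows that $\dim I^\#(S^3_\nu(J),w;\F)$ takes both values $r$ and $r+2$. Hence $H_1(S^3_\nu(J);\F)\neq0$.

In the second statement, $h^*((\cG\oplus\cL)\otimes\cQ)=\dim I^\#(S^3;\F)=1$, while $h^*(\cG\otimes\cQ)$ is even.
\end{proof}

\begin{lemma}\label{lem:generate}
Suppose that $\cG$ is a vector bundle and $\cC$ is a non-zero direct summand of it. Let $\cP$ be a semistable bundle with $s=\slope(\cP\otimes\cC)\geq1/2$. Then the images of all maps $\cC^\vee\to\cP$ generate a subsheaf $\cS\subset\cP$ of full rank.
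\end{lemma}

\begin{proof}
Extend scalars to $\overline\F$. Since $\cS$ is a subsheaf of $\cP$ and a quotient of a sum of copies of $\cC^\vee$, it is filtered by stable torsion-free sheaves $\cQ$ with $0\leq\slope(\cQ\otimes\cC)\leq s$. We claim that each satisfies
\[
h:=h^0(\cQ\otimes\cC)\leq s\rk\cQ\rk\cC.
\]
If $\slope(\cQ\otimes\cC)>0$, this is \eqref{eq:RR}. Otherwise stability of $\cQ$ makes the natural map $\cC^\vee\to\cQ^{\oplus h}$ surjective, and it suffices to show $2h\leq\rk\cC$. There are four cases.
\begin{itemize}
\item If $\rk\cQ\geq2$, compare ranks.
\item If $\cQ$ has rank one and is not locally free, it needs two generators at the cusp.
\item If $\cQ$ is a line bundle not defined over $\F$, it has a Galois conjugate $\cQ'\not\cong\cQ$. Then $\cC^\vee$ surjects onto $(\cQ\oplus\cQ')^{\oplus h}$.
\item If $\cQ$ is a line bundle defined over $\F$, then $h=0$ by Lemma \ref{lem:lines}.
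\end{itemize}
Summing over the factors gives
\[
s\rk\cP\rk\cC=h^0(\cP\otimes\cC)=h^0(\cS\otimes\cC)\leq s\rk\cS\rk\cC.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:splice}]
We use the standard coordinates of $J_1$. The summands $\cG_1,\cL_1,\cG_2,\cL_2$ belong to the slopes $\infty$, $\nu_1$, $0$, $1/\nu_2$.

For the dimension, take $c=1$, which is allowed because the $\nu_i$ are even. The double sum in Theorem \ref{thm:pairing} is the stated expression. The two sides share a slope only when some $\nu_i=0$. In that case $\cL_i$ is a line bundle, and the corresponding $h(\alpha)$ vanishes by Lemma \ref{lem:lines}.

We find the torsion in three steps.

\emph{Step 1: the choice of $c$.} Take $c=\pm1$ if some $\nu_i\neq0$, and $c=\pm1/2$ if $\nu_1=\nu_2=0$. Choose the sign so that $\cG_1\otimes\cG_2$ has positive degree. By \eqref{eq:slope}, $\slope(\cG_1\otimes\cG_2)$ is $1$ or $1/2$. If $\nu_i\neq0$ and $j\neq i$, then $|\nu_i|\geq2$, so replacing $\cG_i$ by $\cL_i$ does not change the cyclic order. Hence
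\[
\slope(\cL_i\otimes\cG_j)=|\nu_i|/|\nu_i-c|\geq2/3.
\]

Choose the splittings $\cF_i=\cG_i\oplus\cL_i$ to respect parity. Then $\cL_i$ is homogeneous, as it is stable. If $\nu_i=0$, then $\cG_i$ has non-zero parts of both parities. Indeed, for large $n$, Proposition \ref{prop:facts}(a) gives
\[
\chi(\cG_i^{\mathrm{even}}(n))-\chi(\cG_i^{\mathrm{odd}}(n))\pm\chi(\cL_i(n))=\chi(\cL_i(n)),
\]
and $\chi(\cG_i(n))$ and $\chi(\cL_i(n))$ are linearly independent functions of $n$.

\emph{Step 2: Bockstein differentials.} By Remark \ref{rmk:integral}, the mod 2 Bockstein spectral sequences of the groups $\Gamma_n(K_i)$ form a spectral sequence of $A$-modules. Localise it at the generic point of $E_\F$. We obtain a spectral sequence $(B_i^k,d_k)$ of $\Z/2$-graded vector spaces, with odd differentials, whose first page is the generic fibre of $\cF_i$.

The integral module is finitely generated in large degrees, so its torsion has bounded exponent there. Hence $\dim B_i^\infty=\rk\cF(K_i;\Q)$. When $M_i(c)$ is a homology sphere, the triangle \eqref{eq:triangle} bounds this rank by $\dim I^\#(M_i(c);\Q)$, whereas $\dim B_i^1=\dim I^\#(M_i(c);\F)$ by \eqref{eq:LY}. The permanent cycles therefore have codimension at least
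\begin{equation}\label{eq:codim}
\tfrac12\big(\dim I^\#(M_i(c);\F)-\dim I^\#(M_i(c);\Q)\big).
\end{equation}

Let $P_i\subset B_i^1$ be the whole space if $\nu_i\neq0$, and the generic fibre of $\cG_i$ if $\nu_i=0$. We claim that $P_1$ or $P_2$ contains an element which is not a permanent cycle. If some $\nu_i\neq0$, this follows from \eqref{eq:codim} and Proposition \ref{prop:facts}(d). Otherwise, Proposition \ref{prop:facts}(d) for both signs gives $r_\Q(J_1)+|\nu_\Q(J_1)|\leq r_1-2$. By \eqref{eq:LY},
\[
\dim I^\#(S^3_{\pm1/2}(J_1);\Q)\leq2r_1-3,\qquad \dim I^\#(S^3_{\pm1/2}(J_1);\F)=2r_1+1.
\]
So \eqref{eq:codim} is at least $2$ for $i=1$, while $P_1$ has codimension $\rk\cL_1=1$. This proves the claim.

\emph{Step 3: a class that does not lift.} The product in part (iii) comes from an integral chain map, so it satisfies the Leibniz rule on every page. It is an isomorphism on the first page. Hence the localised spectral sequence of $K_1\#K_2$ is $B_1^k\otimes B_2^k$.

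Let $k$ be least such that $d_k$ is non-zero on $P_1$ or $P_2$. Say it is non-zero on $P_i$, and let $j$ be the other index. The earlier differentials vanish on $P_j$. So on side $j$ they are zero if $\nu_j\neq0$, and take values in a single parity if $\nu_j=0$. By Step 1, some non-zero homogeneous summand $\cC$ of $\cG_j$ therefore has generic fibre injecting into $B_j^k$.

Choose $\cP$ among $\cG_i^{\mathrm{even}}$, $\cG_i^{\mathrm{odd}}$ and $\cL_i$ so that its generic fibre lies in $P_i$ and is not killed by $d_k$. By Step 1 and Lemma \ref{lem:generate}, there is a section $\xi$ of $\cP\otimes\cC$ with $(d_k\otimes1)\xi\neq0$ in $B_i^k\otimes B_j^k$. The element $(1\otimes d_k)\xi$ lies in a different pair of parities, so $d_k\xi\neq0$.

By part (i), $\xi$ comes from a class in $I^\#(Y;\F)$. If this class lifted to $I^\#(Y;\Z)$, so would its products with all powers of $t$, and $\xi$ would be a permanent cycle. Hence it does not lift, and $I^\#(Y;\Z)$ has 2-torsion.
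\end{proof}

\section{Instanton Homology}\label{sec:inst}

Our references are \cite{KM}, \cite{Sca} and \cite{Don}. For bundle data we follow \cite[\S\S2--3]{LY2}.

\subsection{Cobordism maps and signs}

Write $T^3=S^1\times T$, where $T$ is a 2-torus. The group $I^\#(Y,w)$ is the instanton homology of $Y\#T^3$ for the $U(2)$ bundle with determinant dual to $w+S^1\times\mathrm{pt}$. The determinant one gauge group is enlarged by the mod 2 class dual to $T$, as in \cite[\S5]{KM}. The group has a relative $\Z/4$ grading and an absolute $\Z/2$ grading.

A cobordism $W$, with a framed arc joining the base points and an integral relative 2-cycle $\omega$, induces a map $I^\#(W,\omega)$. The map is unchanged if we add a boundary to $\omega$, and changes at most by a sign if we add twice a cycle.

We orient moduli spaces in the usual way, from a homology orientation of $W$ and the complex orientation at a reducible connection. The signs in gluing laws then depend only on the homology orientations, and not on $\omega$. Call $W$ \emph{definite} if $b^+(W)=0$ and the inclusions of both ends are isomorphisms on $H_1(-;\Q)$. A definite cobordism induces maps of even degree. It has a canonical homology orientation, compatible with composition and with diffeomorphisms.

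\subsection{Integral insertions}

Let $S\in H_2(W;\Z)$ with $\omega\cdot S$ odd. Then $S+T$ pairs evenly with the determinant, so Donaldson's class $\Dmu(S+T)$ is integral. It is, up to sign, the first Chern class of the determinant line of the Dirac operators over a representative surface \cite[\S5.2]{DK}. We take representatives in the complement of a parallel copy of $T$. This is a connected region over which the enlarged gauge group lifts to $SU(2)$, so the class descends to the quotient and is additive in the surface.

Cutting down the moduli spaces by this class gives a map over any $R$, which we call the map \emph{with insertion} $S$. We use at most two insertions at once. The moduli spaces involved then have dimension at most five, and no bubbling occurs.

\subsection{Formal properties}

\begin{proposition}\label{prop:formal}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item \emph{(Floer's triangle; \cite[Theorem 2.1]{Sca}, \cite[\S3]{LY2}.)} Let three closed manifolds form a surgery triad, and let $w$ lie outside the surgery region. Add the core of the filling solid torus to $w$ in any one of the three. Then the 2-handle cobordisms, with bundle data that are products outside the surgery region, give an exact triangle.
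\item \emph{(Excision; \cite[\S5]{KM}, \cite[\S7]{Sca}.)} There is a chain homotopy equivalence
\[
\kappa:C^\#(Y)\otimes C^\#(Y')\to C^\#(Y\#Y').
\]
It is induced by a cobordism which is a product away from the $T^3$ summands, and in which the three copies of $T$ are isotopic. Hence it commutes up to sign with cobordism maps on either factor, with or without insertions. The same holds if $Y'$ has a further $T^3$ summand with its own enlargement of the gauge group.
\item \emph{(Blow-ups; \cite{DK,FS,BS3}.)} Let $e$ be the exceptional sphere of $W\#\CPb$, and allow insertions from $W$. If $\omega\cdot e$ is even, the map is that of $W$ up to sign. If $\omega\cdot e$ is odd, the map vanishes; over $\C$, a further insertion of $\Dmu(e)$ gives the map of $W$ up to sign. \qed
\end{enumerate}
\end{proposition}

The part of a cobordism in (a) over the surgery region is a 4-ball. So its bundle data are determined mod 2: they are $w\times I$, together with the core or cocore disk when one end carries the extra curve.

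\section{Preliminaries for the Proof}\label{sec:prelim}

Fix $K$, with meridian $\mu$. The base point lies in the exterior near $K$, and all arcs joining base points are products.

\subsection{The operators}

Let $W_k(n):Y_n(K)\to Y_{n+k}(K)$ be obtained by attaching $(-1)$-framed 2-handles along $k$ parallel meridians. Suppose first that $K$ is rationally null-homologous, with rational longitude of slope $\ell$. Then the handle of $W_1(n)$ has rational square $-1-1/(n-\ell)$. If $K$ is not rationally null-homologous, the square is $-1$. In both cases $W_1(n)$ is definite for large $n$. Give it the canonical homology orientation then, and any homology orientation for the remaining $n$. Orient $W_k(n)$ by composition.

Let $e_i$ be the core of the $i$th handle, extended by an annulus so that its boundary is $\mu$ in the outgoing end. For $v\in\Z^k$, the cycle $w\times I+\sum v_ie_i$ defines a map
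\[
[v]:\Gamma_n(K,w)\to\Gamma_{n+k}\big(K,w+\textstyle\sum_i v_i\,\mu\big).
\]
Let $t=[0]$ and $s_\pm=[\pm1]$. Let $z_\pm$ be $[\pm1,0]$ with insertion $e_1-e_2$. Finally, put
\[
x=s_+s_-,\qquad y=s_+z_-.
\]
The operators $t,x,y$ preserve $w$ and have degrees $1,2,3$.

\begin{lemma}\label{lem:commute}
The operators $t,s_\pm,z_\pm$ commute with each other.
\end{lemma}

\begin{proof}
The classes $e_i-e_{i+1}$ are represented by embedded spheres of square $-2$, disjoint from $w\times I$ and from the base arc. The Dehn twist in such a sphere is the identity near $\partial W_k$ and exchanges $e_i$ with $e_{i+1}$. It preserves the homology orientation, since it acts trivially on $H_1$ and by reflection in a negative class on $H_2$. So every permutation of the $e_i$ is realised, and a block permutation takes the data of a composite to those of the composite in the other order.
\end{proof}

Put $V=I^\#(Y,w+K)$. Floer's triangle reads
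\begin{equation}\label{eq:triangle}
\cdots\to\Gamma_{n-1}\xrightarrow{\ t\ }\Gamma_n\xrightarrow{\ f_n\ }V\xrightarrow{\ g_{n-1}\ }\Gamma_{n-1}\to\cdots.
\end{equation}
The map $f_n$ attaches a $0$-framed meridian, with the cocore added to the bundle data. The map $g_n$ is the trace of $n$-surgery, with the core added. Relations of the following kind also appear in \cite{LY2}.

\begin{lemma}\label{lem:periodic}
We have $f_{n+2}\,x=\pm f_n$ and $x\,g_n=\pm g_{n+2}$.
\end{lemma}

\begin{proof}
Follow $W_k(n)$ by the cobordism of $f_{n+k}$, and slide each $(-1)$-framed meridian over the $0$-framed one. This exhibits the composite as the $k$-fold blow-up of the cobordism of $f_n$. The exceptional spheres $E_i$ satisfy $E_i-E_j=e_i-e_j$, and each meets the cocore once. Thus the bundle data $\omega$ of $f_{n+k}\circ[v]$ satisfy
\begin{equation}\label{eq:parity}
\omega\cdot E_i\equiv v_i+1\pmod 2.
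\end{equation}
For $x$ both pairings are even, and the first relation follows from Proposition \ref{prop:formal}(c).

For the second, blow down the two $(-1)$-framed meridians of $K$ to obtain the trace of $(n+2)$-surgery. Each exceptional sphere meets the core of the trace once, so the pairings are again even.
\end{proof}

\subsection{The product}

Attach a $0$-framed 2-handle to $Y_m(K)\#Y'_n(K')$ along the band sum of $\mu$ and $-\mu'$. This gives a cobordism $P$ to $(m+n)$-surgery on $K\#K'$; compare \cite{OS}. Define
\[
\Gamma_m(K,w)\otimes\Gamma_n(K',w')\to\Gamma_{m+n}(K\#K',w+w'),\qquad \xi*\xi'=I^\#(P)\,\kappa(\xi\otimes\xi').
\]

\begin{lemma}\label{lem:bilinear}
If $b$ is a monomial in $t,s_\pm,z_\pm$, then
\[
b(\xi*\xi')=\pm(b\xi)*\xi'=\pm\,\xi*(b\xi'),
\]
with signs depending only on the degrees of $b$, $\xi$ and $\xi'$. If $K$ is rationally null-homologous, the signs can be taken to be $+$ for large $m$ and $n$.
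\end{lemma}

\begin{proof}
By Proposition \ref{prop:formal}(b) we may apply $b$ after $\kappa$. The handles of $W_k$ are disjoint from that of $P$, so we may attach the latter first. After this, the oriented framed meridians of $K$, of $K'$ and of $K\#K'$ are isotopic in the complement of $w$, $w'$ and the base point. The three composites are therefore diffeomorphic, by diffeomorphisms that match the classes $e_i$. The signs compare homology orientations, so they depend only on the degrees.

If $K$ is rationally null-homologous, the handle of $P$ has square $-1/(m-\ell)-1/(n-\ell')$. The second term is omitted when $K'$ is not rationally null-homologous. So $P$ is definite for large $m$ and $n$, and we give it the canonical homology orientation.
\end{proof}

Let $U_Z$ be a small $0$-framed unknot in a closed manifold $Z$, which may carry a 1-cycle. For $\zeta\in I^\#(Z)$, let $1_\zeta\in\Gamma_0(U_Z)$ be the image of $\zeta$ under the 1-handle cobordism. When $Z=S^3$ and $\zeta$ is a generator, we write $U$ and $1$.

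\begin{lemma}\label{lem:unit}
The map $\xi\otimes\zeta\mapsto\xi*1_\zeta$ is, up to sign, the composite of
\[
\kappa:\Gamma_m(K)\otimes I^\#(Z)\to I^\#(Y_m(K)\#Z)
\]
with an isomorphism. In particular, $\xi\mapsto\xi*1$ is an isomorphism.
\end{lemma}

\begin{proof}
The 2-handle of $P$ passes once over the 1-handle and cancels it.
\end{proof}

\subsection{The cubic}

\begin{proposition}\label{prop:cubic}
After possibly replacing $x$ by $-x$, there is a polynomial
\[
Q=x^2+a_2t^2x+a_4t^4,\qquad a_2\in\Z,\quad a_4=\pm1,
\]
such that $y^2=xQ$ and $z_+z_-=\pm Q$ on every $\Gamma(K,w;R)$. The map
\[
\Z[t,x,y]/(y^2-xQ)\to\Gamma(U;\Z),\qquad b\mapsto b\cdot1,
\]
is an isomorphism in positive degrees.
\end{proposition}

\begin{proof}
Consider the unknot, for which $V=\Z$. Let $f'_k$ be defined by the same cobordism as $f_k$, but with empty bundle data. For a monomial $b$ of degree $k$ that preserves $w$, the integers $f_k(b\cdot1)$ and $f'_k(b\cdot1)$ are invariants of a twice punctured $\#^k\CPb$. The bundle data pair with $E_i$ as $v_i+1$ in the first case, by \eqref{eq:parity}, and as $v_i$ in the second. By Proposition \ref{prop:formal}(c), each odd exceptional sphere must receive an insertion. This gives the following values, up to sign:
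\[
\begin{array}{c|cccc}
b & t^4 & t^2x & x^2 & z_+z_-\\ \hline
f_4(b\cdot1) & 0&0&1&1\\
f'_4(b\cdot1) & 1&0&0&1
\end{array}
\qquad\qquad f_2(x\cdot1)=\pm1,\quad f_3(y\cdot1)=\pm1.
\]
For example, $z_+z_-$ is $[1,0,-1,0]$ with insertions $E_1-E_2$ and $E_3-E_4$. The odd spheres are $E_2,E_4$ for $f_4$, and $E_1,E_3$ for $f'_4$.

By Lemma \ref{lem:periodic}, for each $n\geq2$ the monomial $x^j$ or $x^jy$ of degree $n$ is sent to $\pm1$ by $f_n$. So \eqref{eq:triangle} breaks into sequences $0\to\Gamma_{n-1}\to\Gamma_n\to\Z\to0$. Also $t\cdot1$ generates $\Gamma_1$, by handle cancellation. Hence the elements $t^ix^j\cdot1$ and $t^ix^jy\cdot1$ of degree $n$ form a basis of $\Gamma_n$ for every $n\geq1$.

Expand $z_+z_-\cdot1$ in this basis. When $\sum v_i=0$ the class $\sum v_ie_i$ has even square, so the $\Z/4$ grading of $b\cdot1$ relative to $t^k\cdot1$ is twice the number of insertions. Therefore $ty$ does not occur. By the table, the coefficients of $x^2$ and $t^4$ are $\pm1$.

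The bundle data of $s_+z_-$ and $s_-z_+$ agree mod 2, so $y^2\cdot1=\pm x\,z_+z_-\cdot1$. After adjusting the sign of $x$, both stated relations hold on the element $1$.

Finally, let $b$ be either relation, so that $b\cdot1=0$. By Lemma \ref{lem:bilinear}, $(b\xi)*1=\pm\,\xi*(b\cdot1)=0$ for every $\xi$. By Lemma \ref{lem:unit}, $b\xi=0$.
\end{proof}

Until Section \ref{sec:coeff}, $A$ denotes $\Z[t,x,y]/(y^2-xQ)$ and $E$ the corresponding Weierstrass cubic.

\section{A Moduli Space Computation}\label{sec:moduli}

In this section the coefficients are $\F$. Let $I^{\#\#}(Y,w)$ be the instanton homology of $Y\#T^3\#T^3$. Each $T^3$ carries the bundle of Section \ref{sec:inst}, and the gauge group is enlarged by the classes dual to both tori $T_1,T_2$. Put $H=I^{\#\#}(S^3)$, and let $\sigma$ be the operator on $H$ defined by the integral class $\Dmu(T_2-T_1)$.

\begin{proposition}\label{prop:sigma}
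The space $H$ has dimension four, and $\sigma$ has rank at least two.
\end{proposition}

\begin{proof}
Each $T^3$ has two flat connections. They are irreducible and non-degenerate, and the enlarged gauge group exchanges them. The critical set for $T^3\#T^3$ is therefore a single Morse--Bott copy of $SO(3)$, the space of gluing parameters.

We first restrict the determinant line of $T_2-T_1$ to this set. Lift the gluing parameter to $g\in SU(2)$. The connections over $T_1$ and $T_2$ do not depend on $g$, which trivialises the line. The parameters $g$ and $-g$ are identified by the gauge transformation equal to $1$ on the first summand and $-1$ on the second. The Dirac operator over $T_2$ has odd index, so this transformation acts on the line by $-1$. Thus $\Dmu(T_2-T_1)$ restricts to the non-zero element of $H^2(SO(3);\Z)$, and its reduction mod 2 generates $H^2(SO(3);\F)$.

Choose a small perturbation whose critical points $p_0,\dots,p_3$ are those of the standard Morse function on $SO(3)$, with $p_i$ of index $i$. Moduli spaces from $p_i$ to $p_j$ have dimension $i-j$ modulo $4$. Those of dimension exactly $i-j$ have small energy and are spaces of Morse trajectories, as in the connected sum theorem \cite{Fuk}, \cite[\S7.4]{Don}. On these, $\sigma$ is the cap product. Hence, mod 2,
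\[
\partial p_1=\partial p_2=\partial p_3=0,\qquad \sigma p_3=p_1,\qquad \sigma p_2=p_0.
\]
For grading reasons $\partial p_0=\lambda p_3$ and $\sigma p_0=\lambda'p_2$ for some $\lambda,\lambda'\in\F$. Then $\lambda p_1=\sigma\partial p_0=\partial\sigma p_0=0$, so the differential vanishes.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Integer surgeries}

\begin{proof}[Proof of coherence and of (i)]
Let $V_n\subset V$ be the image of $f_n$. By \eqref{eq:triangle},
\[
(\coker t)_n\cong V_n,\qquad(\ker t)_{n-1}\cong V/V_n.
\]
By Lemma \ref{lem:periodic}, $V_n\subset V_{n+2}$. Up to sign, $x$ acts on $\coker t$ by these inclusions, and on $\ker t$ by the projections $V/V_n\to V/V_{n+2}$. Since $V$ is finitely generated, $V_n=V_{n+2}$ for large $n$. So $\Gamma_{\geq0}$ is finitely generated over $R[t,x]$, and $\cF$ is coherent.

Let $L^i$ be the local cohomology of $\Gamma$ with respect to the ideal $(t,x)$. It vanishes in large degrees. The sets $t\neq0$ and $x\neq0$ cover $E$, so $L^2_n=H^1(\cF(n))$ and there are exact sequences
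\[
0\to L^0_n\to\Gamma_n\to H^0(\cF(n))\to L^1_n\to0.
\]

Put $D_n=\big(\bigcup_kV_{n+2k}\big)/V_n$. The description of $x$ above gives
\[
H^0_{(x)}(\coker t)=0=H^1_{(x)}(\ker t),\qquad H^1_{(x)}(\coker t)_n\cong D_n\cong H^0_{(x)}(\ker t)_{n-1}.
\]
So the complex $t:\Gamma(-1)\to\Gamma$, placed in degrees $-1$ and $0$, has local hypercohomology $\bigoplus_nD_n$ in degrees $\pm1$ and zero otherwise. Its long exact sequence breaks into
\begin{gather*}
0\to D_n\to L^0_{n-1}\xrightarrow{t}L^0_n\to0,\\
0\to L^1_{n-1}\xrightarrow{t}L^1_n\to D_n\to L^2_{n-1}\xrightarrow{t}L^2_n\to0.
\end{gather*}
Descending induction on $n$ shows first that $L^1=0$, and then, if $R\neq\Z$, that $L^0_n$ and $L^2_n$ have the same length.
\end{proof}

\subsection{Triads and connected sums}

\begin{proof}[Proof of (ii)]
The statement about the unknot is Proposition \ref{prop:cubic}. By Lemma \ref{lem:commute}, $s_\pm$ and $z_\pm$ are $A$-linear maps between $\Gamma(K,w)$ and $\Gamma(K,w+\mu)$. Their composites are $\pm x$ and $\pm Q$. Since $a_4=\pm1$, the sets $x\neq0$ and $Q\neq0$ cover $E$. So near each point either $s_+$ or $z_+$ induces an isomorphism of sheaves.

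Consider a cobordism of knot exteriors, with bundle data, which is a product near the boundary torus. It induces a map on each $\Gamma_n$. Choose its homology orientation for one $n$, and transport this to all $n$ by commuting the cobordism past $W_1$. The resulting map commutes with $t$, $x$ and $y$, because these are all defined on composites of $W_1$. Applying this to cylinders gives the dependence on the homology class of $w$. Applying it to the three cobordisms of a triad gives an exact triangle of $A$-modules, and hence of sheaves.
\end{proof}

\begin{proof}[Proof of (iii)]
By Lemma \ref{lem:bilinear}, the product induces a map
\[
\pi:\cF(K,w)\otimes\cF(K',w')\to\cF(K\#K',w+w').
\]
Fix $(K,w)$, and call the exterior of $K'$ \emph{good} if $\pi$ is an isomorphism for every $w'$.

A triad in the exterior of $K'$ is also a triad in the exterior of $K\#K'$. Its handles are disjoint from that of $P$, so $\pi$ maps one triangle to the other, with squares commuting up to sign. The source triangle is exact because $\cF(K,w)$ is locally free. By the five lemma, if two members of a triad are good then so is the third.

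Next take $K'=U_Z$ with $w'$ away from the unknot. By Propositions \ref{prop:formal}(b) and \ref{prop:cubic}, the map $b\otimes\zeta\mapsto b\cdot1_\zeta$ identifies $\cF(U_Z,w')$ with $\cO\otimes I^\#(Z,w')$. By Lemma \ref{lem:bilinear}, $\pi$ is then induced by $\xi\otimes\zeta\mapsto\pm\,\xi*1_\zeta$. For large $m$ the $R$-module $\Gamma_m(K)$ is free, being the sections of a vector bundle. So $\pi$ is an isomorphism by Lemma \ref{lem:unit} and the K\"unneth theorem.

The map $\pi$ commutes with the local isomorphisms $s_\pm$ and $z_\pm$, so we may add any number of meridians to $w'$. Changing the framing only shifts degrees. Thus $O_n\#U_Z$ has good exterior for every integer $n$. Triads then show that the connected sum of $Z$ with any solid torus is good. By Lemma \ref{lem:generation}, every exterior is good.
\end{proof}

\subsection{The coefficients of the cubic}\label{sec:coeff}

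Section \ref{sec:seifert} now applies. Suppose that $E_\C$ were smooth. On a smooth complex curve, tensor products of semistable bundles are semistable. The bundle $\cV_{-1/2}\otimes\cV_{1/3}\otimes\cV_{1/7}$ has degree $-1$, so we would have $\dim I^\#(\Sigma(2,3,7);\C)=1$. This contradicts Proposition \ref{prop:facts}(c).

Hence $x(x^2+a_2x+a_4)$ has a repeated root. As $a_4=\pm1$, this means $a_4=1$ and $a_2=\pm2$. So $Q=(x+\varepsilon t^2)^2$, and $A$ is the ring of the introduction.

\subsection{Characteristic two}

\begin{proof}[Proof of (iv)]
Form $\widetilde\Gamma=\bigoplus_nI^{\#\#}(Y_n(K),w)$. It carries the operators $t$ and $x$. It also carries two versions $y_1,y_2$ of $y$, according to whether $T_1$ or $T_2$ is used in the insertion.

Excision along $T_2$ identifies $\widetilde\Gamma$ with $\Gamma\otimes H$ so that $y_2=y\otimes1$. Excision along $T_1$ gives a second identification, in which $y_1=y\otimes1$. Both respect $t$ and $x$. The cobordism and bundle defining $y$ are those defining $tx$, and the two insertions differ by $\Dmu(T_2-T_1)$. So in the second identification
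\[
y_2=y\otimes1+tx\otimes\sigma.
\]
Since $y_1^2=xQ=y_2^2$, the case $K=U$ shows that $\sigma^2=0$. By Proposition \ref{prop:sigma}, $H$ is free of rank two over $\F[\sigma]/\sigma^2$.

For a sheaf $\cG$ on $E_\F$, let $\cG^\sigma$ be $\cG\otimes\F[\sigma]/\sigma^2$, with $y$ acting as $y+tx\sigma$. The two descriptions of $(\widetilde\Gamma,y_2)$ give
\begin{equation}\label{eq:descent}
\cF^{\oplus4}\cong(\cF^\sigma)^{\oplus2}.
\end{equation}
The functor $\cG\mapsto\cG^\sigma$ is exact, and $\cG^\sigma$ is an extension of $\cG$ by itself. So the functor preserves torsion subsheaves and Harder--Narasimhan filtrations. Consequently \eqref{eq:descent} also holds for each torsion-free Harder--Narasimhan factor $\cG$ of $\cF$.

The singular point lies in the chart $tx\neq0$, whose coordinate ring is
\[
\Lambda=\F[x^{\pm1}][y]/(y^2+x^3+x).
\]
Let $G$ be the $\Lambda$-module of $\cG$ on this chart. The $\Lambda$-linear map
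\[
\Lambda\otimes_{\F[x^{\pm1}]}G\to G^\sigma,\qquad 1\otimes g\mapsto g,\quad y\otimes g\mapsto yg+x\sigma g,
\]
is bijective because $x$ is a unit. Since $G$ is torsion-free, it is free over $\F[x^{\pm1}]$, and so $G^\sigma$ is free over $\Lambda$. By \eqref{eq:descent}, $G$ is projective. Hence every factor $\cG$ is locally free.

It remains to split the filtration. If $\cG$ is one of these bundles and $\cG'$ is a torsion sheaf or a factor with $\slope\cG'>\slope\cG$, then $\Ext^1(\cG,\cG')=\Hom(\cG',\cG)^*=0$. This completes the proof of Theorem \ref{thm:main}.
\end{proof}

\appendix

\section{Generation by Surgery Triads}\label{app}

Finite generation of bordered manifolds under surgery triads is due to Baldwin and Bloom; see Culler \cite{Cul} and Ni \cite{Ni}. We prove the version used above.

\begin{lemma}\label{lem:generation}
Let $\fS$ be a class of compact connected oriented 3-manifolds with parametrised torus boundary. Suppose that $\fS$ contains the third member of a surgery triad whenever it contains two, and that it contains every connected sum of a solid torus with a closed manifold. Then $\fS$ contains every such manifold.
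\end{lemma}

\begin{proof}
Replace $\fS$ by the class of $N$ such that $N\#Z\in\fS$ for all closed $Z$ and all parametrisations. This class satisfies the same hypotheses. If two surgeries on a knot at distance one lie in $\fS$, then all surgeries on it do, by moving through the Farey tessellation. Let $C$ be the product of a pair of pants with $S^1$.

\emph{Step 1: unions $N$ of solid tori and $p$ copies of $C$ lie in $\fS$.} We induct on $p$, the case $p=0$ being given. Suppose first that a solid torus is present, so that it is adjacent to a copy of $C$. Refilling it along any slope dual to the fibre turns this pair into $T^2\times I$ and lowers $p$. Two such slopes are at distance one, so $N\in\fS$.

Suppose there is no solid torus. Let $\gamma$ be an essential simple curve on one of the gluing tori. Surgery on $\gamma$ with the torus framing cuts along the torus, fills both sides along $\gamma$, and joins them by a connected sum. The result lies in $\fS$ by the previous case. It forms a triad with $N$ and with $N$ reglued by a Dehn twist along $\gamma$. We may therefore change the gluing maps freely, and assume that $N=\Sigma\times S^1$, where $\Sigma$ has positive genus and one boundary circle.

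Let $B(r,s)$ be the exterior of one Borromean ring after $r$- and $s$-surgery on the other two. The product of a one-holed torus with $S^1$ is $B(0,0)$. So $N=N'\cup B(0,0)$, where $N'$ is made of $p-1$ copies of $C$. If $r$ or $s$ is $\infty$, then $B(r,s)$ is the sum of a solid torus and a closed manifold, and $N'\cup B(r,s)\in\fS$ by induction. The trefoil exterior $B(1,1)$ is the union of $C$ and two solid tori, so $N'\cup B(1,1)\in\fS$ by the first case. One triad now gives $N'\cup B(1,0)\in\fS$, and another gives $N\in\fS$.

\emph{Step 2.} Let $N$ be obtained from the exterior of an oriented link $L\subset S^3$ by gluing on solid tori and copies of $C$ and $T^2\times I$, which may also be glued to each other. By the Lickorish--Wallace theorem every $N$ has this form. We show that $N\in\fS$ by induction on the number of crossings in a diagram of $L$.

If $L$ is an unlink, its exterior is a connected sum of solid tori. Then $N$ is the sum of a closed manifold and a manifold from Step 1.

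In general, crossing changes in the diagram turn $L$ into an unlink. Each change is $\pm1$-surgery on a crossing circle having linking number zero with $L$. It suffices to show that $0$-surgery on this circle gives a member of $\fS$. That surgery turns $L$ into a link in $S^1\times S^2$ meeting a non-separating sphere in two points of opposite sign. Cutting its exterior along the resulting annulus gives the exterior of the oriented resolution of $L$. Regluing identifies two meridional annuli, which amounts to attaching one copy of $C$. The resolution has fewer crossings, so the inductive hypothesis applies.
\end{proof}

\end{document}
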